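\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\divi}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title[Abundance for slc threefolds in mixed characteristic]{Abundance for semi-log canonical threefolds in mixed characteristic}
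\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the abundance conjecture for semi-log canonical threefolds which are projective and flat over $\bZ$, with no primes excluded. The same holds over every Dedekind domain of mixed characteristic whose residue fields are locally finite or of characteristic greater than five. Along the way, we give a criterion, which ignores closed points, for the map associated to a nef line bundle to descend from the normalisation.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the abundance conjecture for arithmetic threefolds. We first describe the problem and our results. A criterion for gluing maps, which is independent of the Minimal Model Program, is discussed separately in Subsection \ref{ss:gluing}.

The Minimal Model Program aims to replace a variety by one whose canonical divisor is nef. The abundance conjecture predicts that this divisor is then \emph{semiample}, so that its multiples define a fibration. For arguments by induction, and for the study of degenerations, one needs the conjecture for log canonical (lc) pairs and for their non-normal counterparts, the semi-log canonical (slc) pairs. For threefolds of characteristic zero, these two cases were settled in \cite{KMM94} and \cite{Fuj00}. In positive characteristic, the lc case has recently been obtained over perfect fields with $p>42$ in \cite{BWX26}; see \cite{Qin26} for slc pairs. In mixed characteristic, the three-dimensional Minimal Model Program was established in \cite{BMP23}, and Bernasconi, Brivio, and Stigant used it to treat Kawamata log terminal (klt) pairs.

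\begin{theorem}[{\cite[Theorem 1.1]{BBS24}}]\label{thm:BBS}
Let $R$ be a finite-dimensional excellent domain with a dualising complex, whose closed points have residue characteristic greater than five. Let $X\to T$ be a projective morphism of quasi-projective $R$-schemes with positive-dimensional image, and let $(X,\Delta)$ be a three-dimensional klt pair. If $K_X+\Delta$ is nef over $T$, then it is semiample over $T$.
\end{theorem}

\noindent When the klt pair has $K_X+\Delta$ big, small primes are allowed as well, provided that the base is a Dedekind domain with locally finite residue fields (\cite[Corollary 1.3]{Wit22}) or that $X$ is $\bQ$-factorial (\cite[Theorem H]{BMP23}). Here, a field is \emph{locally finite} if it is algebraic over a finite field.

Beyond klt pairs, Posva proved abundance for families of surfaces such that $(X,\Delta+X_s)$ is slc for every closed fibre $X_s$ (\cite[Theorem 4.3]{Pos23}). In this situation the fibres are slc surfaces, and semiampleness can be checked on them by \cite{Wit24}. The fibres of a general lc threefold, however, may be non-reduced and far from slc. Our main result requires nothing of the fibres.

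\begin{theorem}\label{thm:main}
Let $R$ be a Dedekind domain of characteristic zero such that the residue field at every maximal ideal is locally finite or has characteristic $p>5$. Let $(X,\Delta)$ be an slc pair with $\bQ$-boundary such that $X$ is flat of relative dimension two over $R$ and projective over a quasi-projective $R$-scheme $T$. If $K_X+\Delta$ is nef over $T$, then it is semiample over $T$.
\end{theorem}

\noindent In particular, abundance holds for all slc threefolds which are projective and flat over $\bZ$ or $\bZ_p$, including at the primes $2$, $3$, and $5$. As far as we know, the theorem is new already for normal $X$. Theorem \ref{thm:local} is a version over excellent local bases of any dimension. One case remains open, namely that of residue fields of characteristic $p\leq 5$ which are not locally finite. For these we only show, when $X$ is normal, that the expected fibration exists as a map to an algebraic space (Proposition \ref{prop:normal}).

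\begin{corollary}\label{cor:fg}
Let $R$ be a Dedekind domain of characteristic zero whose maximal ideals have residue characteristic $p>5$. Let $(X,\Delta)$ be an lc pair with $\bQ$-boundary, flat of relative dimension two over $R$, and let $\pi\colon X\to T$ be a projective morphism to a quasi-projective $R$-scheme. Then the $\cO_T$-algebra
\[
\bigoplus_{m\geq 0}\pi_*\cO_X(\fl{m(K_X+\Delta)})
\]
is finitely generated. In particular, flips exist for such pairs.
\end{corollary}

The proof of Theorem \ref{thm:main} has three steps. The first deals with numerically trivial $K_X+\Delta$. For normal $X$ we move the closed fibre into the boundary, in the spirit of \cite{Xu15,Wal18}. For non-normal $X$ we glue trivialisations using residues, following the ideas of Fujino \cite{Fuj00} and Koll\'ar \cite[Chapter 4]{Kol13}. This is the only step which uses the Minimal Model Program for threefolds, and over locally finite fields its three-dimensional case is not needed.

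In the second step, we construct the fibration for normal $X$ as a map to an algebraic space. Here we combine abundance for slc surfaces with the threshold argument from the proof of \cite[Theorem 0.5]{Kee99}, which was adapted to lc pairs in \cite{MNW15} and to mixed characteristic in \cite{Wit22}. In the third step, we descend the fibration from the normalisation. Hacon and Xu \cite{HX16} do so in characteristic zero by Koll\'ar's gluing theory; see \cite{Pos25} for gluing of stable families of surfaces in mixed characteristic.

\subsection{Gluing away from closed points}\label{ss:gluing}

To descend a fibration from the normalisation, one has to show that a certain equivalence relation on its base is finite. Koll\'ar's method compares the log canonical centres lying over a given point by running a Minimal Model Program. Over a closed point this is a three-dimensional problem, whereas over any other point only surfaces appear, and their birational geometry is understood in every characteristic. The following result says that the closed points may be ignored.

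\begin{theorem}\label{thm:gluing}
Let $X$ be a reduced scheme projective over the spectrum $T$ of an excellent local ring, and let $\nu\colon\bar X\to X$ be its normalisation. Let $L$ be a nef line bundle on $X$ such that $L|_{X_\bQ}$ is semiample and $\nu^*L$ has an associated contraction $h\colon\bar X\to\bar Z$ with $\bar Z$ projective over $T$. Consider the equivalence relation on geometric points of $\bar Z$ generated by
\[
h(x)\sim h(x')\quad\text{whenever}\quad \nu(x)=\nu(x').
\]
If the class of every geometric point lying over a non-closed point of $\bar Z$ is finite, then $L$ is endowed with a map.
\end{theorem}

\noindent The terminology is recalled in Subsection \ref{ss:criteria}. Once all the classes are known to be of bounded size, the map is obtained by taking a quotient, as in \cite{CT20} and \cite[Section 4.3]{Wit24}. We use Theorem \ref{thm:gluing} in both the second and the third step.

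\section{Preliminaries}

Unless stated otherwise, $T$ is the spectrum of a strictly henselian excellent local ring with a dualising complex and with residue field $k$ of characteristic $p>0$. Schemes are projective over $T$, their canonical sheaves are defined using the dualising complex of $T$, and dimension means absolute dimension. Nefness, bigness, semiampleness, and numerical equivalence are relative to $T$. We write $X_k$ for the closed fibre and $X_\bQ$ for $X\times_{\Spec\bZ}\Spec\bQ$. Since $T$ is local, a numerically trivial line bundle is semiample if and only if it is torsion.

A \emph{geometric point} of $X$ is an element of $X(\Omega)$, where $\Omega$ is an algebraically closed field over $T$. We call it \emph{generic} or \emph{non-closed} if its image in $X$ is so.

We follow \cite{Kol13} for singularities of pairs. All boundaries are effective $\bQ$-divisors, and lc pairs are normal. An \emph{lc place} is a divisor over the pair with discrepancy $-1$. Log resolutions exist in dimension at most three (\cite{CP19}, see also \cite[Section 2]{BMP23}). Being slc, lc, or dlt is preserved by base change to a strict henselisation.

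\subsection{Criteria for semiampleness}\label{ss:criteria}

A \emph{contraction} is a proper morphism $f\colon X\to Z$ with $f_*\cO_X=\cO_Z$. Let $L$ be a nef line bundle on $X$. A morphism $f\colon X\to Z$ to a proper algebraic space is \emph{associated to $L$} if, for every integral closed subscheme $V\subseteq X$, we have $\dim f(V)<\dim V$ exactly when $L|_V$ is not big. If such a morphism exists, then $L$ is \emph{endowed with a map} (EWM), and the associated contraction is unique. The union $\bE(L)$ of all $V$ on which $L$ is not big is closed, and $L$ is not big on any of its irreducible components. See \cite[Section 2]{Wit22}.

\begin{theorem}\label{thm:criteria}
Let $L$ be a nef line bundle on a scheme $X$ projective over an excellent scheme.
\begin{enumerate}
\item If $L|_{\bE(L)}$ and $L|_{X_\bQ}$ are EWM, then so is $L$.
\item If $L|_{X_\bQ}$ is EWM, and so is the pullback of $L$ by a finite universal homeomorphism, then $L$ is EWM.
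\item If $L$ is semiample on $X_\bQ$ and on every fibre of positive characteristic, then it is semiample.
\item Let $f\colon X\to Z$ be a contraction to an excellent algebraic space. If a multiple of $L|_{X_\bQ}$ descends to $Z_\bQ$, and $L$ is torsion on every fibre of $f$ of positive characteristic, then a multiple of $L$ descends to $Z$.
\end{enumerate}
\end{theorem}

\noindent Part (1) is the EWM variant of \cite[Theorem 1.2]{Wit22}, proved in the same article. The other parts are \cite[Theorem 2.22, Theorem 1.2, and Proposition 4.3]{Wit24}.

\begin{theorem}[{\cite[Theorem 1.4]{Wit22} and \cite[Lemma 17]{Kol12}}]\label{thm:quotient}
Let $Z$ be projective over an excellent scheme $S$. Let $E\subseteq Z\times_SZ$ be a reduced closed subscheme which is finite over $Z$ and defines an equivalence relation on geometric points. Suppose that some finite $S$-morphism $Z_\bQ\to Z'$ is constant on the classes. Then there is a finite surjective morphism from $Z$ to a proper algebraic space over $S$ whose geometric fibres are the classes.
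\end{theorem}

\begin{lemma}[{\cite[Lemmas 2.11 and 2.17]{CT20} and \cite[Section 2.4]{BBS24}}]\label{lem:pullback}
Let $g\colon X\to Z$ be a surjective morphism of normal integral projective $T$-schemes.
\begin{enumerate}
\item A line bundle $M$ on $Z$ is semiample if and only if $g^*M$ is so.
\item If $g$ is a contraction, then $M$ is EWM if and only if $g^*M$ is so.
\item Suppose that $g$ is an equidimensional contraction and $Z$ is regular. If a nef line bundle on $X$ is torsion on the generic fibre of $g$, then a multiple of it descends to $Z$.
\end{enumerate}
\end{lemma}

\subsection{Adjunction}\label{ss:adjunction}

Let $Y$ be normal of dimension at most three, and let $B\geq 0$ be such that $K_Y+B$ is $\bQ$-Cartier. Let $S$ be a component of $B$ of coefficient one, with normalisation $S^\nu$. For even $m$ such that $m(K_Y+B)$ is Cartier, the Poincar\'e residue is a canonical isomorphism
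\[
\Res\colon\cO_Y(m(K_Y+B))|_{S^\nu}\xrightarrow{\ \simeq\ }\cO_{S^\nu}(m(K_{S^\nu}+B_S)),
\]
where $B_S\geq 0$ is the different. We use the following standard facts; see \cite[Theorem 2.31 and Section 4.1]{Kol13}.
\begin{enumerate}
\item[(A1)] If $(Y,B)$ is lc, then so is $(S^\nu,B_S)$. Moreover, if $S'$ is the $S_2$-ification of a union of components of $\fl B$, then $(K_Y+B)|_{S'}=K_{S'}+\Delta'$ for an slc pair $(S',\Delta')$.
\item[(A2)] If $B_S$ has coefficient less than one at a point of codimension one, then $S$ is regular at the image of this point, and no other component of $B$ of coefficient at least one passes through it. This is inversion of adjunction for surfaces (\cite[Theorem 5.1]{Tan18}) applied to the strict henselisation.
\item[(A3)] If $(Y,B)$ is dlt and two components of $\fl B$ meet, then the two iterated residues along a component of their intersection agree.
\item[(A4)] Suppose that a contraction $Y\to U$ has generic fibre $(\bP^1,0+\infty)$, and let $S_1$ and $S_2$ be the closures of $0$ and $\infty$. Then the birational map $S_1\dashrightarrow S_2$ over $U$ matches the residues of any trivialisation of $\cO_Y(m(K_Y+B))$. Indeed, on the generic fibre it equals $\eta\otimes(du/u)^m$ for a rational pluricanonical form $\eta$ on $U$.
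\end{enumerate}

Now let $(X,\Delta)$ be slc, let $\nu\colon\bar X\to X$ be the normalisation, and write $K_{\bar X}+\bar B=\nu^*(K_X+\Delta)$. Let $D$ be the normalisation of the union of those components of the conductor in $\bar X$ which lie over nodes with two geometric branches. (In characteristic two there may also be inseparable nodes, which play no role for us.) Exchanging the branches defines an involution $\tau$ of $D$ over $X$. A section of $\omega_X$ has opposite residues on the two branches. Hence the residue along $D$ of a local section of $\cO_X(m(K_X+\Delta))$ is $\tau$-invariant for even $m$, and $\tau$ preserves the different $B_D$ (cf.\ \cite[Section 5.1]{Kol13}).

\begin{lemma}\label{lem:tau}
The geometric fibres of $\nu$ are the classes of the equivalence relation generated by identifying the images in $\bar X$ of $d$ and $\tau(d)$, for geometric points $d$ of $D$.
\end{lemma}
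\begin{proof}
The points of $\bar X$ over a geometric point $x$ correspond to the irreducible components of $\Spec\cO^{\sh}_{X,x}$. This scheme is $S_2$, and so connected in codimension one by Hartshorne's theorem. If two of its components share a point of codimension one, then this point is a node with two branches, and the corresponding points of $\bar X$ are related by $\tau$.
\end{proof}

\subsection{Results from the Minimal Model Program}

\begin{theorem}[{\cite[Section 4]{Tan18} and \cite[Theorems G and H]{BMP23}}]\label{thm:mmp}
Let $(Y,B)$ be a connected $\bQ$-factorial dlt pair projective over a scheme $U$, which is quasi-projective over a finite-dimensional excellent domain with a dualising complex. Suppose that $\dim Y=2$, or that $\dim Y=3$, the image of $Y$ in $U$ has positive dimension, and $U$ has no residue fields of characteristic $2$, $3$, or $5$. Then some $(K_Y+B)$-MMP over $U$ terminates with a minimal model or a Mori fibre space. If $(Y,B)$ is klt, $L$ is nef over $U$, and $L-(K_Y+B)$ is ample over $U$, then $L$ is semiample over $U$.
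\end{theorem}

\noindent Running such a program on a log resolution shows that lc pairs in this range have $\bQ$-factorial dlt modifications which extract any given finite set of lc places.

We also use the connectedness theorem for birational morphisms of surfaces (see \cite[Theorem 5.2]{Tan18} and its proof). It implies that a crepant birational map of dlt surfaces induces a bijection between the connected components of their reduced boundaries.

\begin{theorem}[{\cite[Theorem 1]{Pos23}}]\label{thm:surfaces}
Let $(S,\Delta)$ be an slc surface pair which is projective over a quasi-projective scheme $U$ over a field. If $K_S+\Delta$ is nef over $U$, then it is semiample over $U$.
\end{theorem}

\noindent We need positive-dimensional $U$ only in characteristic zero, for which see also \cite{HX16}.

\subsection{Automorphisms of curves}

Over an imperfect field, a regular curve with ample canonical divisor can have infinitely many automorphisms. The following weaker finiteness will be sufficient.

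\begin{lemma}\label{lem:curves}
Let $(C,B)$ be a connected projective lc curve over a separably closed field $k$ of characteristic $p>0$, with $\deg(K_C+B)\geq 0$. Then every automorphism of $(C,B)$ acts with finite order on $H^0(C,m(K_C+B))$ for all sufficiently divisible $m$. If $K_C+B$ is ample, then every finitely generated group of automorphisms of $(C,B)$ is finite.
\end{lemma}
\begin{proof}
Let $H$ be the Zariski closure of the powers of an automorphism in the automorphism scheme of $C$. It is a smooth commutative algebraic group. Suppose that its image in $\mathrm{GL}(H^0(C,m(K_C+B)))$ contains an element of infinite order. Unipotent groups have finite exponent in characteristic $p$, so this image contains a non-trivial torus over $\bar k$. By Chevalley's theorem, the maximal torus of $H_{\bar k}$ acts non-trivially on sections. This torus is the closure of its prime-to-$p$ torsion, so it is defined and split over $k$.

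Thus we get an action of $\bG_m$ on $(C,B)$ which is non-trivial on sections. Then $C$ is a projective line over $H^0(C,\cO_C)$, and $B$ is supported on the fixed points $0$ and $\infty$. As $\deg(K_C+B)\geq0$, we have $B=0+\infty$. But $(du/u)^m$ is invariant, a contradiction.

If $K_C+B$ is ample, then the action is faithful for suitable $m$, and a finitely generated linear torsion group is finite.
\end{proof}

\section{Descending maps from the normalisation}

In this section we prove Theorem \ref{thm:gluing}. Here $T$ may be the spectrum of any excellent local ring. The use of symmetric powers in the following lemma is classical (cf.\ \cite[Lemma 21]{Kol12}).

\begin{lemma}\label{lem:bounded}
Let $Z$ be projective over $T$, and let $E\subseteq Z\times_TZ$ be a closed subscheme which is finite over both factors. Consider the equivalence relation on geometric points generated by $E$. If the class of every non-closed geometric point is finite, then the cardinalities of all classes are bounded.
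\end{lemma}
\begin{proof}
We use induction on $d=\dim Z$, the case $d=0$ being clear. We are free to replace $Z$ by a finite cover, and $E$ by the preimage of the union of $E$ and the diagonal. Hence we may assume that $Z$ is normal and $E$ is symmetric.

Let $E'$ be the union of the $d$-dimensional components of $E$. Under either projection, each of them surjects onto a $d$-dimensional component of $Z$. We first construct a quotient by $E'$. Take a generic geometric point of a $d$-dimensional component of $Z$. Its $E'$-class $\{\xi_1,\ldots,\xi_n\}$ is finite by assumption and consists of generic points. The union $Z_1$ of the components containing some $\xi_i$ is stable under $E'$.

Let $Q$ be the union of the $\mathfrak S_n$-translates of the closure of $(\xi_1,\ldots,\xi_n)$ in the $n$-fold product of $Z_1$ over $T$, with the reduced structure. Every pair $(\xi_i,\xi_j)$ lies on the diagonal or in an iterated composite of $E'$. These are closed and finite over both factors. It follows that the first projection $Q\to Z_1$ is finite, and that the coordinates of any geometric point of $Q$ are $E'$-equivalent.

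Every component of $Q$ dominates a component of $Z_1$, and the coordinates of a generic geometric point of $Q$ enumerate a full $E'$-class. Therefore the finite morphism
\[
Q/\mathfrak S_{n-1}\to Z_1
\]
is bijective on generic geometric points. Since $Z_1$ is normal, it is a universal homeomorphism, and we replace $Z_1$ by $Q/\mathfrak S_{n-1}$. Each geometric fibre of $Z_1\to Q/\mathfrak S_n$ is the set of coordinates of a point of $Q$, and so lies in one $E'$-class. Conversely, the two induced maps from the part of $E'$ over $Z_1$ to $Q/\mathfrak S_n$ agree on generic geometric points, hence on all of them.

Repeating this for the remaining $d$-dimensional components, we obtain a finite surjection $q\colon Z\to Z'$ of projective $T$-schemes whose geometric fibres are the $E'$-classes. The other components of $E$ have dimension less than $d$. Thus their image $E''$ in $Z'\times_TZ'$ lies in $Z''\times_TZ''$ for a closed subscheme $Z''\subseteq Z'$ of dimension less than $d$. Every $E$-class is either a fibre of $q$ or the preimage of an $E''$-class in $Z''$. We conclude by applying the inductive hypothesis to $Z''$ and $E''$.
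\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
Let $E$ be the image of $\bar X\times_X\bar X$ in $\bar Z\times_T\bar Z$. A curve in the closed fibre of $\bar X\times_X\bar X$ is contracted by either map to $\bar Z$ exactly when $L$ has degree zero on it. Hence $E$ is finite over both factors. By Lemma \ref{lem:bounded}, the equivalence relation generated by $E$ is a composite of finitely many copies of $E$. In particular, it is closed and finite over $\bar Z$.

Let $X_\bQ\to Z'$ be the semiample fibration of $L|_{X_\bQ}$. Then $\bar X_\bQ\to Z'$ factors through a finite morphism $\bar Z_\bQ\to Z'$, which is constant on the classes. Theorem \ref{thm:quotient} now yields a quotient $\bar Z\to Z$.

Let $X^*$ be the image of $\bar X$ in $X\times_TZ$. The projection $X^*\to X$ is proper and bijective on geometric points, so it is a finite universal homeomorphism. As $\bar X\to X^*$ and $\bar Z\to Z$ are finite and surjective, the morphism $X^*\to Z$ is associated to the pullback of $L$. Thus $L$ is EWM by Theorem \ref{thm:criteria}(2).
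\end{proof}

\section{The proof of abundance}

We now carry out the three steps described in the introduction.

\subsection{Numerically trivial case}

This subsection is devoted to the following statement.

\begin{proposition}\label{prop:trivial}
Let $(X,\Delta)$ be an slc pair of dimension at most three with $K_X+\Delta\equiv0$. If $\dim X=3$, suppose that $p>5$, that the generic points of $X$ have characteristic zero, and that $(K_X+\Delta)|_{X_\bQ}$ is semiample. Then $(K_X+\Delta)|_{X_k}$ is torsion. If $X$ is normal, then $K_X+\Delta\sim_\bQ0$.
\end{proposition}

We begin by choosing a convenient model. In characteristic zero, this argument is well known (cf.\ \cite[Proposition 2.1]{Fuj00} and \cite[Section 4.4]{Kol13}).

\begin{lemma}\label{lem:model}
Let $(V,B)$ be a connected lc pair of dimension $n\in\{2,3\}$ which is not klt and satisfies $K_V+B\equiv0$. If $n=3$, suppose that $p>5$ and $V_\bQ\neq\emptyset$. Fix finitely many lc places. Then they appear as divisors on a $\bQ$-factorial dlt pair $(Y,B_Y)$, crepant birational to $(V,B)$, for which one of the following holds.
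\begin{enumerate}
\item[(a)] The divisor $\fl{B_Y}$ contains the closed fibre set theoretically. In particular, it is connected.
\item[(b)] There is a contraction $g\colon Y\to U$ with $\dim U<n$ such that a multiple of $K_Y+B_Y$ descends to $U$ and a component of $\fl{B_Y}$ dominates $U$. Moreover, if $\fl{B_Y}$ is disconnected, then the generic fibre of $g$ is $(\bP^1,0+\infty)$, and $\fl{B_Y}$ has exactly two connected components, containing $0$ and $\infty$ respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $(V,B)$ is $\bQ$-factorial and dlt. Run a $(K_V+B-\fl B)$-MMP over $T$, and let $(V',B')$ be the resulting transform of $(V,B)$. By the negativity lemma, these two pairs are crepant birational. As $(V',B'-\fl{B'})$ is klt, the non-klt locus of $(V',B')$ is $\fl{B'}$, which is therefore non-empty.

Let $(Y,B_Y)\to(V',B')$ be a $\bQ$-factorial dlt modification on which the given places appear. Since $V'$ is $\bQ$-factorial, the exceptional locus is a union of divisors, and these are lc places. Hence $\fl{B_Y}$ is the preimage of $\fl{B'}$, and the two have the same connected components.

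If $V'$ is a minimal model, then $-\fl{B'}$ is nef. This divisor meets the closed fibre, which is connected, and so contains it. This is case (a).

Otherwise, we have a Mori fibre space $V'\to U$, and $\fl{B'}$ is ample over $U$. A multiple of $K_{V'}+B'$ descends to $U$ by Theorem \ref{thm:mmp}. Since $\rho(V'/U)=1$, the horizontal components of $\fl{B'}$ are ample over $U$. The vertical ones are numerically trivial over $U$, so each contains a fibre and meets all the horizontal ones. Thus, if $\fl{B'}$ is disconnected, then it has no vertical components and has two disjoint horizontal ones. These are finite over $U$, as each is disjoint from a relatively ample divisor. The generic fibre is then a regular curve on which $K_{V'}+B'$ has degree zero and $B'$ has two points of coefficient one. Such a curve is $(\bP^1,0+\infty)$, which gives (b).
\end{proof}

Next, we set up the gluing of trivialisations. A \emph{log Calabi--Yau pair} is a connected lc pair $(V,B)$ with $K_V+B\sim_\bQ0$. A \emph{volume form} on it is a trivialisation of $\cO_V(m(K_V+B))$ for some even $m>0$. Viewed as a rational pluricanonical form, it determines $B$ and all the discrepancies. So a birational map of log Calabi--Yau pairs is crepant exactly when it takes volume forms to volume forms.

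The ring $H^0(V,\cO_V)$ is local, and its residue field is purely inseparable over $k$. Hence a unit $u$ on $V$ has a well-defined value $\bar u\in\bar k^\times$. Put
\[
\Lambda=\bar k^\times\otimes_\bZ\bQ=k^\times\otimes_\bZ\bQ.
\]
The \emph{ratio} of volume forms $\sigma$ and $\sigma'$ of degrees $m$ and $m'$ is $\bar u\otimes\frac1{mm'}\in\Lambda$, where $u=\sigma^{m'}/\sigma'^{m}$. Identifying forms with trivial ratio, we get a $\Lambda$-torsor $P(V)$. Crepant birational maps over $T$ induce isomorphisms of these torsors, and so does the residue $P(V)\to P(S^\nu)$ for every component $S$ of $\fl B$.

Let $\cC$ be the class of log Calabi--Yau pairs $(V,B)$ such that either $\dim V\leq1$, or $\dim V=2$ and the pair is not klt, or $\dim V=2$ and $V_\bQ\neq\emptyset$.

\begin{lemma}\label{lem:rigid}
If $(V,B)\in\cC$ is klt, then every crepant birational self-map $\phi$ over $T$ acts trivially on $P(V)$.
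\end{lemma}
\begin{proof}
The map $\phi$ acts by a translation and $\Lambda$ is torsion free, so we may replace $\phi$ by a power. Thus we may assume that it acts trivially on $A=H^0(V,\cO_V)$. Then $\phi^*\sigma=u\sigma$ for a volume form $\sigma$ and some $u\in A^\times$, and it suffices to see that $u$ is a root of unity.

If $V_\bQ\neq\emptyset$, then the generic fibre of $V\to\Spec A$ is a projective klt pair in characteristic zero with torsion log canonical divisor. Its pluricanonical representations are finite by \cite[Theorem 1.1]{FG14}, as required. In the remaining cases, either $V=\Spec A$ and $\phi$ is the identity, or $V$ is a curve over $k$ and Lemma \ref{lem:curves} applies.
\end{proof}

\begin{lemma}\label{lem:normalise}
One can choose $\epsilon(V)\in P(V)$ for all $(V,B)\in\cC$ compatibly with crepant birational maps and residues.

Moreover, suppose that $p>5$ and that $(V,B)$ is a log Calabi--Yau threefold with $V_\bQ\neq\emptyset$. If $\fl B$ has at least two components, then $(S^\nu,B_S)\in\cC$ for each component $S$, and a single element of $P(V)$ has residue $\epsilon(S^\nu)$ along all of them.
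\end{lemma}
\begin{proof}
For klt pairs in $\cC$, make an arbitrary choice for one member of each crepant birational class, and transport it to the others. This is unambiguous by Lemma \ref{lem:rigid}.

We treat pairs which are not klt by induction on $n=\dim V$, including the threefolds of the second assertion. An lc place $S$, realised on a dlt model, gives a log Calabi--Yau pair $(S^\nu,B_S)$ which is well defined up to crepant birational equivalence. If this pair lies in $\cC$, let $\epsilon_S\in P(V)$ be the element with residue $\epsilon(S^\nu)$. It is enough to show that any two distinct lc places $S$ and $S'$ give pairs in $\cC$, and that $\epsilon_S=\epsilon_{S'}$. For $n\leq2$ we can then set $\epsilon(V)=\epsilon_S$.

If $n=1$, then the existence of two lc places forces $(V,B)$ to be $(\bP^1,0+\infty)$ over a field, and we use (A4). If $n\geq2$, take a model $(Y,B_Y)$ from Lemma \ref{lem:model} containing $S$ and $S'$.

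Suppose that two components $S_1$ and $S_2$ of $\fl{B_Y}$ meet. A component of $S_1\cap S_2$ is an lc place of both, so both lie in $\cC$. By (A3) and the inductive hypothesis, $\epsilon_{S_1}=\epsilon_{S_2}$.

Suppose that $\fl{B_Y}$ is disconnected, and let $S_1$ and $S_2$ be its components dominating $U$. They lie in $\cC$, since their generic points have characteristic zero when $n=3$. By (A4), $\epsilon_{S_1}=\epsilon_{S_2}$.

By Lemma \ref{lem:model}, a chain of steps of these two kinds joins $S$ to $S'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
We proceed by induction on $n=\dim X$ and write $L=K_X+\Delta$.

First suppose that $X$ is normal and connected. If $n\leq1$, then $X$ is finite over $T$ or is a curve over $k$, and the assertion follows from Riemann--Roch. If $X$ is a surface over $k$, it follows from Theorem \ref{thm:surfaces}. Otherwise, some element $f$ of the maximal ideal of $T$ is non-zero on $X$. After adding a rational multiple of $\divi(f)$ to $\Delta$, we may assume that $(X,\Delta)$ is lc but not klt. Our hypotheses and conclusion are invariant under crepant birational maps, so we may replace $(X,\Delta)$ by a model from Lemma \ref{lem:model}.

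In case (b), we have $L\sim_\bQ g^*M$. By induction, $L$ is torsion on the normalisation of a component of $\fl\Delta$ dominating $U$. So $M$ is semiample by Lemma \ref{lem:pullback}(1), and $L\sim_\bQ0$.

In case (a), let $S'$ be the $S_2$-ification of $S=\fl\Delta$. Then $S'\to S$ is a universal homeomorphism. Indeed, it is an isomorphism if $n=2$. If $n=3$, then $S$ is a $\bQ$-Cartier divisor on a normal threefold, so its strict henselisations at closed points have connected punctured spectra by Grothendieck's connectedness theorem (\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}). By (A1) and induction, $L$ is torsion on $S'_k$. As $S'_k\to X_k$ is a finite universal homeomorphism in characteristic $p$, it is also torsion on $X_k$.

If $t\in T$ is a non-closed point of characteristic $p$, then the base change of $X$ to $\cO^{\sh}_{T,t}$ has dimension less than $n$, and $L|_{X_t}$ is torsion by induction. Finally, $L|_{X_\bQ}$ is semiample, by assumption if $n=3$ and because $\dim X_\bQ\leq1$ if $n=2$. Thus $L\sim_\bQ0$ by Theorem \ref{thm:criteria}(3).

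Now let $X$ be slc, with the notation of Subsection \ref{ss:adjunction}. By the above, the components $\bar X_j$ of $\bar X$ are log Calabi--Yau pairs. We claim that there are elements $\epsilon_j\in P(\bar X_j)$ whose residues along $D$ are matched by $\tau$.

If all the components $D_i$ of $D$ lying over $\bar X_j$ belong to $\cC$, then Lemma \ref{lem:normalise} allows us to take $\epsilon_j$ with residues $\epsilon(D_i)$. These are matched by $\tau$. If $D_i\notin\cC$, then $\tau(D_i)\notin\cC$. By the same lemma, each of them is the only component of $D$ over its component of $\bar X$. If $\tau(D_i)\neq D_i$, choose one of the two elements arbitrarily and the other to match it. If $\tau(D_i)=D_i$, any choice works, because an involution acts trivially on a torsor under a torsion free group. This proves the claim.

Represent the $\epsilon_j$ by volume forms of a common, sufficiently divisible degree $m$. They give a trivialisation $\sigma$ of $\nu^*\cO_X(mL)$. After raising it to a power, the unit $\tau^*(\Res\sigma)/\Res\sigma$ has value $1$ on every component of $D$. Since residues of local sections of $\cO_X(mL)$ are $\tau$-invariant, Lemma \ref{lem:tau} shows that $\sigma$ is constant on the geometric fibres of $\bar X_k\to X_k$. Therefore the image of $\sigma|_{\bar X_k}$ in the total space of $\cO_X(mL)|_{X_k}$ maps to $X_k$ by a finite universal homeomorphism, and this map trivialises the line bundle. Hence $L|_{X_k}$ is torsion.
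\end{proof}

\subsection{Normal case}

The next result holds for every residue field $k$.

\begin{proposition}\label{prop:normal}
Let $(X,\Delta)$ be a connected lc pair of dimension at most three with $X_\bQ\neq\emptyset$. If $L=K_X+\Delta$ is nef and $L|_{X_\bQ}$ is semiample, then $L$ is EWM.
\end{proposition}
\begin{proof}
Suppose first that $L$ is not big. On the generic fibre of $X$ over its image in $T$, the divisor $L$ defines a fibration of positive relative dimension. A projective model over $T$ of the base of this fibration has dimension at most two. By flattening and resolution of surfaces, we get a birational contraction $X'\to X$ with $X'$ normal, and an equidimensional contraction $g\colon X'\to Z'$ onto a regular such model.

By Lemma \ref{lem:pullback}, we have $L|_{X'}\sim_\bQ g^*M$, where $M$ is nef and big and $M|_{Z'_\bQ}$ is semiample. The locus $\bE(M)$ is a finite union of curves over $k$ on which $M$ has degree zero. Thus $M$ is EWM by Theorem \ref{thm:criteria}(1), and so is $L$ by Lemma \ref{lem:pullback}(2).

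From now on $L$ is big, and we write $L\sim_\bQ A+F$ with $A$ ample and $F$ effective. By Theorem \ref{thm:criteria}(1), it suffices to show that $L$ is EWM on $\Sigma=\bE(L)$. We will apply Theorem \ref{thm:gluing} to $\Sigma$.

If a component of $\Sigma$ is a curve, or a surface not contained in $X_k$, then $L$ is numerically trivial on it, being nef and not big. On the normalisation of any component where $L\equiv0$, the associated contraction is the Stein factorisation over $T$. Let $S_1,\ldots,S_r$ be the remaining components. They are surfaces over $k$ contained in the support of $F$, and they satisfy $L^2\cdot S_i=0$ and $L\cdot A\cdot S_i>0$. Set
\[
\lambda_i=\frac{1-\coeff_{S_i}\Delta}{\coeff_{S_i}F}\geq0.
\]

We claim that $L|_{S_i^\nu}$ defines a fibration $S_i^\nu\to\Gamma_i$ onto a curve. Let $S'$ be the $S_2$-ification of the union of those $S_i$ for which $\lambda_i=0$. Then $L|_{S'}$ is semiample by (A1) and Theorem \ref{thm:surfaces}, which settles these components. If $\lambda_i>0$, adjunction for $\Delta+\lambda_iF$ gives an effective divisor $B_i$ with
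\begin{equation}\label{eq:adjunction}
K_{S_i^\nu}+B_i\sim_\bQ\big((1+\lambda_i)L-\lambda_iA\big)|_{S_i^\nu}.
\end{equation}
Hence $K_{S_i^\nu}\cdot L<0$. By Riemann--Roch on a resolution, $h^0(S_i^\nu,mL)$ is unbounded. A nef divisor on a surface with Iitaka dimension one and self-intersection zero is semiample, which proves the claim.

It remains to check that the classes of non-closed geometric points are finite. Over a non-closed point of $T$, the targets of our contractions have finite fibres, so only the generic geometric points of the $\Gamma_i$ need attention. Call the fibre of $S_i^\nu(\Omega)\to\Gamma_i(\Omega)$ over such a point a \emph{line of level $\lambda_i$}. Say that two distinct geometric points of the normalisation of $\Sigma$ are \emph{glued} if they have the same image in $\Sigma$.

A glued point of a line lies over the generic point of one of finitely many curves dominating $\Gamma_i$. So a line has only finitely many glued points. Since $L$ is positive on these curves, a point of a line can only be glued to points of lines. Our task is thus to show that every connected configuration of lines is finite. We prove this for configurations of lines of level at most $\lambda$, by induction on $\lambda\in\{0,\lambda_1,\ldots,\lambda_r\}$.

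For $\lambda=0$, note that $S'$ is isomorphic to its image away from closed points. Hence a connected configuration is mapped to a single geometric point by the semiample fibration of $L|_{S'}$. The relevant curves $\Gamma_i$ are finite over the base of this fibration, so the configuration is finite.

Let $\lambda=\lambda_i>0$. By \eqref{eq:adjunction}, the divisor $K_{S_i^\nu}+B_i$ has negative degree on the generic fibre of $S_i^\nu\to\Gamma_i$. So $B_i$ has degree less than two there, and its components of coefficient at least one meet each line in at most one point altogether. Every $S_j$ with $\lambda_j\leq\lambda$ has coefficient at least one in $\Delta+\lambda F$. By (A2), a line of level $\lambda$ therefore has at most one point which is glued to a point of a line of level at most $\lambda$.

Consequently, a connected configuration of lines of level at most $\lambda$ either consists of lines through a single point of $\Sigma$, or consists of one connected configuration of lines of lower level together with lines meeting it. In both cases it is finite.
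\end{proof}

\subsection{Non-normal case}

\begin{proposition}\label{prop:nonnormal}
Let $(X,\Delta)$ be an slc pair of dimension at most three whose generic points have characteristic zero, and let $L=K_X+\Delta$. If $\nu^*L$ and $L|_{X_\bQ}$ are semiample, then $L$ is EWM.
\end{proposition}
\begin{proof}
We keep the notation of Subsection \ref{ss:adjunction}. Let $h\colon\bar X\to\bar Z$ and $D\to W$ be the semiample fibrations defined by $L$. Both $\bar Z$ and $W$ are normal, there is a finite morphism $W\to\bar Z$, and $\tau$ induces an involution of $W$. Consider the equivalence relation on geometric points of $W$ generated by $w\sim\tau(w)$, and by $w\sim w'$ whenever $w$ and $w'$ have the same image in $\bar Z$. By Lemma \ref{lem:tau} and Theorem \ref{thm:gluing}, it suffices to show that the classes of non-closed points are finite. In characteristic zero this holds because $L|_{X_\bQ}$ is semiample. So fix an algebraically closed field $\Omega$ of characteristic $p$ over $T$.

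We introduce a finite group and a finite groupoid. Suppose that a component $\bar X_j\to\bar Z_j$ of $h$ has relative dimension one, and that the components of $W$ dominating $\bar Z_j$ have total degree two over it. Then their union has a covering involution. Let $\iota$ be the involution of $W$ given by these covering involutions, and by the identity elsewhere. The group $G$ generated by $\tau$ and $\iota$ is finite. Indeed, $\iota$ is trivial on the components of characteristic $p$. On any other component, the orbit of a generic geometric point lies in a finite class, and its stabiliser acts trivially on that component.

Let $\cV$ be the set of normalisations of the one-dimensional components of $\fl{B_D}$ which are finite over $W$. Each $V\in\cV$ carries a different $B_V$, with $K_V+B_V=L|_V$. Consider the groupoid generated by the isomorphisms between the pairs $(V,B_V)$ which are induced by $\tau$ or are defined over $\bar Z$. There are finitely many such generators. Each $V$ is either finite over $T$, or a curve over $k$ with $K_V+B_V$ ample. Hence the groupoid is finite by Lemma \ref{lem:curves}.

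Call a non-closed $\Omega$-point of $W$ or $\bar Z$ \emph{special} if it is the image of an $\Omega$-point of some $V\in\cV$.

\begin{claim}\label{claim}
Let $z\in\bar Z(\Omega)$ be a non-closed point in the image of $W$.
\begin{enumerate}
\item If $z$ is not special, then any two distinct points of $W$ over $z$ are exchanged by $\iota$.
\item If $z$ is special, then so is every point of $W$ over it. Moreover, given $V,V'\in\cV$ and points $v\in V(\Omega)$ and $v'\in V'(\Omega)$ over $z$, some isomorphism $(V,B_V)\to(V',B_{V'})$ over $\bar Z$ takes $v$ to $v'$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $\zeta\in\bar Z$ be the image of $z$. It is neither closed nor generic. Thus the base change of $\bar X$ to $\cO_{\bar Z,\zeta}$ has dimension one or two. In the former case it equals $\Spec\cO_{\bar Z,\zeta}$, so $z$ is not special and has a single preimage in $W$.

In the latter case, take a dlt modification $Y_0$ of this surface, and let $(Y,B_Y)$ be its base change to $T'=\Spec\cO^{\sh}_{\bar Z,z}$. This is a dlt log Calabi--Yau pair over $T'$. Write $\nu^*\cO_X(mL)=h^*H$ with $m$ even. A generator of $H$ at $\zeta$ gives a volume form $\sigma$ on $Y$.

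By a \emph{node} we mean a point where two components of $\fl{B_Y}$ meet. These components are regular, and their differents have coefficient one exactly at the nodes. The points of $W$ over $z$ correspond to the connected components of $D\times_{\bar Z}T'$, which are among the irreducible components of $\fl{B_Y}$. The points $v$ over $z$ correspond to the nodes on these components.

A component of $\fl{B_Y}$ contains at most two nodes, and if it contains two, then it is $(\bP^1,0+\infty)$ over a field. Further, apply Lemma \ref{lem:model} over $T'$, together with the connectedness theorem for surfaces. We find that if $\fl{B_Y}$ is disconnected, then $T'$ is one-dimensional and the generic fibre of $Y\to T'$ is $(\bP^1,0+\infty)$. In this case $\fl{B_Y}$ has exactly two connected components, which contain the two sections $S_1$ and $S_2$, respectively.

For (1), two distinct points over $z$ give two components without nodes. These must be $S_1$ and $S_2$, and so the points are exchanged by $\iota$.

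For (2), there is at least one node. In the disconnected case, $S_1$ contains a node if and only if $S_2$ does, by (A4). Hence every component contains a node, which is the first assertion. Furthermore, any two nodes are joined by a sequence of moves of two kinds: passing to the other node on the same component, and, in the disconnected case, passing between the nodes on $S_1$ and $S_2$. By (A3) and (A4), each move gives an isomorphism of residue fields over $k(\zeta)^{\mathrm{sep}}$ which matches the iterated residues of $\sigma$. These fields are purely inseparable over $k(\zeta)^{\mathrm{sep}}$, and so they are all identified with the same subfield $N\subseteq\Omega$.

The absolute Galois group of $k(\zeta)$ acts on $Y$ over $Y_0$. The two components through a node lie over distinct divisors of $Y_0$, because $Y_0$ is a dlt model. So an element fixing a node fixes both components through it, and hence fixes every node reached from it by a move. It follows that all the nodes have the same stabiliser. The subfield of $N$ fixed by this stabiliser is the image of the function field of $V$ under $v$, and also that of $V'$ under $v'$.

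We obtain an isomorphism $V\to V'$ over $\bar Z$ which takes $v$ to $v'$ and matches the iterated residues of $\sigma$. Now $mB_V$ is the difference between the divisor of $\sigma|_V$, viewed as a rational section of $H|_V$, and the divisor of its iterated residue, viewed as a rational pluricanonical form. Thus the isomorphism takes $B_V$ to $B_{V'}$.
\end{proof}

The involution $\tau$ preserves special points. By Claim \ref{claim}, the class of a non-closed point of $W(\Omega)$ is therefore contained either in an orbit of $G$, or in the image of an orbit of our finite groupoid. Hence it is finite.
\end{proof}

We now put the three steps together.

\begin{theorem}\label{thm:local}
Let $T$ be the spectrum of an excellent local ring with a dualising complex, whose residue field is locally finite or has characteristic $p>5$. Let $(X,\Delta)$ be an slc pair of dimension at most three, projective over $T$, whose generic points have characteristic zero. If $L=K_X+\Delta$ is nef and $L|_{X_\bQ}$ is semiample, then $L$ is semiample.
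\end{theorem}
\begin{proof}
Semiampleness descends along faithfully flat base change (\cite[Lemma 2.12]{CT20}), so we may assume that $T$ is strictly henselian.

Suppose first that $L$ is EWM, with associated contraction $f\colon X\to Z$. By uniqueness, $f_\bQ$ is the semiample fibration of $L|_{X_\bQ}$, so a multiple of $L|_{X_\bQ}$ descends to $Z_\bQ$. Let $z\in Z$ be a point of characteristic $p$. If $z$ is not closed, then the base change of $X$ to $\cO^{\sh}_{Z,z}$ has dimension at most two, and $L|_{X_z}$ is torsion by Proposition \ref{prop:trivial}. If $z$ is closed and $p>5$, the same proposition applies. Otherwise, $X_z$ is projective over a locally finite field, and every numerically trivial line bundle on it is torsion (\cite[Lemma 2.16]{Kee99}).

By Theorem \ref{thm:criteria}(4), we get $mL\sim f^*M$ for some $m>0$ and a line bundle $M$ on $Z$. Every integral closed subspace of $Z_k$ is the image of a subvariety of $X_k$ of the same dimension, on which $L$ is nef and big. So $M|_{Z_k}$ is ample by the Nakai--Moishezon criterion for algebraic spaces (\cite[Theorem 3.11]{Kol90}). As $Z$ is proper over the local scheme $T$, the line bundle $M$ is ample, and $L$ is semiample.

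By Proposition \ref{prop:normal}, this proves the theorem when $X$ is normal. In general, it shows that $\nu^*L$ is semiample. Then $L$ is EWM by Proposition \ref{prop:nonnormal}, and hence semiample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The ring $R$ is excellent and $R\otimes\bQ$ is its fraction field. Thus $X_\bQ$ is a surface over a field, and $(K_X+\Delta)|_{X_\bQ}$ is semiample by Theorem \ref{thm:surfaces}. Semiampleness may be checked over the local rings of $T$ at closed points, and we have just dealt with those of characteristic zero. At any other closed point, the residue field is finite over a residue field of $R$, and Theorem \ref{thm:local} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fg}]
We may assume that $X$ is connected and, after a dlt modification, that $(X,\Delta)$ is $\bQ$-factorial and dlt. If $K_X+\Delta$ is not pseudo-effective over $T$, then the algebra vanishes in positive degrees. Otherwise, Theorem \ref{thm:mmp} provides a minimal model with the same algebra. Its log canonical divisor is semiample by Theorem \ref{thm:main}, which gives finite generation. When $\pi$ is a flipping contraction, the flip is the relative Proj of this algebra.
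\end{proof}

\begin{thebibliography}{KMM94}

\bibitem[BBS24]{BBS24} F.~Bernasconi, I.~Brivio, and L.~Stigant, \emph{Abundance theorem for threefolds in mixed characteristic}, arXiv:2111.08970.

\bibitem[BMP23]{BMP23} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023).

\bibitem[BWX26]{BWX26} F.~Bernasconi, J.~Witaszek, and Z.~Xu, \emph{Abundance for threefolds in characteristic $p>42$}, arXiv:2610.10439.

\bibitem[CP19]{CP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[CT20]{CT20} P.~Cascini and H.~Tanaka, \emph{Relative semi-ampleness in positive characteristic}, Proc. Lond. Math. Soc. \textbf{121} (2020).

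\bibitem[FG14]{FG14} O.~Fujino and Y.~Gongyo, \emph{Log pluricanonical representations and the abundance conjecture}, Compos. Math. \textbf{150} (2014).

\bibitem[Fuj00]{Fuj00} O.~Fujino, \emph{Abundance theorem for semi log canonical threefolds}, Duke Math. J. \textbf{102} (2000).

\bibitem[HX16]{HX16} C.~Hacon and C.~Xu, \emph{On finiteness of B-representations and semi-log canonical abundance}, Adv. Stud. Pure Math. \textbf{70} (2016).

\bibitem[Kee99]{Kee99} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem[KMM94]{KMM94} S.~Keel, K.~Matsuki, and J.~McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. \textbf{75} (1994).

\bibitem[Kol90]{Kol90} J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990).

\bibitem[Kol12]{Kol12} J.~Koll\'ar, \emph{Quotients by finite equivalence relations}, in Current developments in algebraic geometry, Cambridge University Press, 2012.

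\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics \textbf{200}, Cambridge University Press, 2013.

\bibitem[MNW15]{MNW15} D.~Martinelli, Y.~Nakamura, and J.~Witaszek, \emph{On the basepoint-free theorem for log canonical threefolds over the algebraic closure of a finite field}, Algebra Number Theory \textbf{9} (2015).

\bibitem[Pos23]{Pos23} Q.~Posva, \emph{Abundance for slc surfaces over arbitrary fields}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023).

\bibitem[Pos25]{Pos25} Q.~Posva, \emph{Gluing for stable families of surfaces in mixed characteristic}, Algebr. Geom. (2025).

\bibitem[Qin26]{Qin26} S.~Qin, \emph{Abundance for semi log canonical threefolds in positive characteristic}, arXiv:2611.35857.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

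\bibitem[Tan18]{Tan18} H.~Tanaka, \emph{Minimal model program for excellent surfaces}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[Wal18]{Wal18} J.~Waldron, \emph{The LMMP for log canonical 3-folds in characteristic $p>5$}, Nagoya Math. J. \textbf{230} (2018).

\bibitem[Wit22]{Wit22} J.~Witaszek, \emph{Keel's base point free theorem and quotients in mixed characteristic}, Ann. of Math. \textbf{195} (2022).

\bibitem[Wit24]{Wit24} J.~Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. \textbf{173} (2024). Numbering as in the arXiv version of June 2021.

\bibitem[Xu15]{Xu15} C.~Xu, \emph{On the base-point-free theorem of 3-folds in positive characteristic}, J. Inst. Math. Jussieu \textbf{14} (2015).

\end{thebibliography}

\end{document}
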